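\documentclass[twoside]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs,hyperref}
\usepackage[linesnumbered,ruled]{algorithm2e}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hh}{\mathsf{H}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator*{\argmin}{argmin}

\title{The Complexity of Adaptive Sketching for High-Dimensional Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, for every spectrum and up to logarithmic factors, how many adaptive linear measurements of a data matrix are needed to solve ridge regression. For an $n\times d$ matrix with $n\le d$, singular values at most $\sigma_j$ and regularization parameter $\lambda$, the answer is $d+\sum_j\min\{j,\sigma_j/\sqrt\lambda\}$. The lower bound holds for all randomized algorithms, with arbitrary exact measurements and unlimited adaptivity. It implies that solving an $N\times N$ linear system with condition number $\chi$ to a small constant relative error takes $\Theta(N\min\{N,\chi\})$ measurements. The matching algorithm combines a two-sided sketch with a fractional-order iteration, and needs polynomially fewer measurements than adaptive subspace methods under polynomial spectral decay. The same formula governs kernel methods. For positive definite systems with condition number $\kappa\le(n/\log n)^2$, we also find the sharp dependence on the accuracy, $\Theta(n\min\{n,\sqrt\kappa\log(1/\varepsilon)\})$, so that no sketching scheme improves on conjugate gradients in the worst case. Our lower bounds rest on showing that a large affine space of matrices cannot stay away from the singular matrices.
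\end{abstract}

\section{Introduction}

Random subspace methods, iterative sketching and randomized preconditioning are standard tools for large-scale optimization~\cite{GR,PW,FTU,DMY}. All of them access the data matrix through linear measurements, and they differ in how the measurements are chosen. Lacotte, Pilanci and Pavone~\cite{LPP} showed that a subspace adapted to the data can be far better than an oblivious one, and quantified the gain through the spectrum of the data matrix. Lower bounds for oblivious embeddings followed in~\cite{LP}. These results leave open how much adaptivity can achieve when the algorithm may choose any sketch at any time. In this paper, we answer this question for ridge regression and kernel ridge regression.

Most known lower bounds concern matrix-vector products. Braverman, Hazan, Simchowitz and Woodworth~\cite{BHSW} used the smallest eigenvalue of a Wishart matrix to prove such a bound for regression. Derezi\'nski, Epperly and Meyer~\cite{DEM} showed that, in high enough dimension, systems with condition number $\kappa$ need $\Omega(\kappa\log(1/\varepsilon))$ products, and $\Omega(\sqrt\kappa\log(1/\varepsilon))$ in the positive definite case. Shamir~\cite{Sha} gave a proof in which the dimension is quadratic in the number of products. General linear measurements, including bilinear ones~\cite{RWZ}, can be much more powerful. For example, a single one gives the trace. In this model, Kacham and Woodruff~\cite{KW} bounded the number of adaptive rounds needed for low-rank recovery.

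The closest work to ours is that of Dorn et al.~\cite{Dorn}. By studying Wishart matrices on affine slices, they prove that minimizing a quadratic in dimension $n$ takes $\Omega(n\min\{n,\sqrt\kappa\})$ function values, each of which is a rank-one measurement of the Hessian. This bound does not grow with $\log(1/\varepsilon)$. It also does not carry over to measurements of the data matrix, which is a square root of the Hessian. For the saddle-point form of ridge regression, where function values are measurements of the data matrix, they obtain $\Omega(n\min\{n,\kappa^{1/4}\})$. We prove the optimal exponent $\kappa^{1/2}$ for the data matrix, and the optimal factor $\log(1/\varepsilon)$ for the Hessian.

Our algorithm builds on the randomized range finder~\cite{HMT} and on two-sided low-rank sketches~\cite{CW,TYUC}. Yue, Yang, Fang and Lin~\cite{Yue} showed that a heavy-ball method minimizes a quadratic with a number of function values governed by the trace of the square root of its Hessian. We obtain a bound of this type from measurements of the data matrix, and we remove the cost of the large singular values. The use of fractional-order memory to accelerate a stochastic method while keeping it stable appears in the work of Yarotsky~\cite{Yar}.

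\subsection{Contributions}

We characterize the number of adaptive measurements needed for ridge regression, as a function of the whole spectrum and up to logarithmic factors. Both the lower bound and the algorithm are new. We deduce the complexity of general linear systems at constant accuracy, up to universal constants. We extend the characterization to kernel methods, and we show that conjugate gradients are optimal for positive definite systems jointly in the dimension, the condition number and the accuracy.

\subsection{An overview of our results}

Given $A\in\R^{n\times d}$ with $n\le d$, the problem studied in~\cite{LPP} is
\begin{equation}\label{eq:primal}
x^*=\argmin_{x\in\R^d}F(x),\qquad F(x)=f(Ax)+\frac\lambda2\|x\|^2,
\end{equation}
where $f$ is convex and smooth. We take $f(w)=\frac12\|w-b\|^2$, so our lower bounds also hold for the general problem.

A \emph{measurement} returns the exact value of $\tr(G^\top A)$ for a matrix $G$ chosen by the algorithm. The choice may be any Borel function of a random seed and of the previous answers. Computation is free. A product with $A$ or $A^\top$ costs at most $d$ measurements, and forming the sketches $S=A^\top\wt S$ and $AS$ of~\cite{LPP}, with $m$ columns, costs $(n+d)m$.

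Fix a profile $\sigma_1\ge\dots\ge\sigma_n\ge0$ with $\sigma_1>0$. The algorithm knows the profile, $\lambda$ and $b$. Let $T_A(\varepsilon)$ be the least number of measurements that suffices to return $\wt x$ with $\|\wt x-x^*\|\le\varepsilon\|x^*\|$ with probability at least $2/3$, for every $b$ and every $A$ whose singular values satisfy $\sigma_j(A)\le\sigma_j$. Set
\[
s_j=\frac{\sigma_j}{\sqrt\lambda},\qquad \kappa=1+s_1^2,\qquad
\cD=\max_{j}\,j\min\{j,s_j\},\qquad \cW=\sum_{j=1}^n\min\{j,s_j\}.
\]
The last two quantities satisfy $\cD/2\le\cW\le(1+\log n)\cD$. Section~\ref{sec:main} shows that $T_A$ equals $d+\cW$ up to logarithms. Section~\ref{sec:alg} presents the algorithm, and Section~\ref{sec:kernel} treats measurements of the kernel matrix $AA^\top$.

Throughout, $c$ and $C$ are positive universal constants that may change from line to line. We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_F$ for the Frobenius norm and $\|\cdot\|_*$ for the nuclear norm.

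\section{Optimization from adaptive linear measurements}\label{sec:main}

Our main result is the following. It is proved, together with its corollary, in Appendix~\ref{app:main}.

\begin{theorem}[Complexity of adaptive sketching]\label{th:main}
There is a universal constant $\varepsilon_0>0$ such that, for every profile, every $\lambda>0$ and every $\varepsilon\le\varepsilon_0$,
\[
c\,(d+\cD)\;\le\;T_A(\varepsilon)\;\le\;C\,(d+\cW)\log(2d)\log(2\kappa/\varepsilon).
\]
The upper bound uses only measurements of the form $u^\top Av$.
\end{theorem}

For a flat spectrum and constant accuracy, no logarithmic gap remains.

\begin{corollary}[Worst-case complexity]\label{cor:flat}
If $n=d$ and $\sigma_1=\dots=\sigma_n$, then $T_A(\varepsilon_0)=\Theta(d\min\{d,\sqrt\kappa\})$. Further, let $N,\chi\ge C$. Computing $B^{-1}g$ to relative Euclidean error $\varepsilon_0$ with probability $2/3$, for all $B\in\R^{N\times N}$ with singular values in $[1,\chi]$, takes $\Theta(N\min\{N,\chi\})$ measurements of $B$.
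\end{corollary}

After adaptive measurements, a Gaussian matrix is still Gaussian, but on an arbitrary affine subspace. The rotational invariance used in~\cite{BHSW} is then lost. We replace it with the plurisubharmonicity of the log-determinant, in the spirit of Jensen's formula for the zeros of a holomorphic function. For $M\in\mathbb C^{L\times L}$ and $\tau\in(0,1)$, set $\eta=\tau/\sqrt L$ and
\[
P=(MM^\hh+\eta^2I)^{-1},\qquad
\Psi(M)=\frac{\eta^2}{L}(\tr P)^2,\qquad
\Xi(M)=\frac1L\log\det\frac{MM^\hh+\eta^2I}{L}.
\]
A complex Gaussian is called standard if its entries are independent, circularly symmetric and of variance one.

\begin{lemma}[Near-singularity on Gaussian slices]\label{lem:psh}
Let $\bar M$ be fixed, and let $W$ be a centered, circularly symmetric Gaussian matrix whose covariance on $\mathbb C^{L\times L}$ is at most the identity. For every $\delta\in(0,1)$,
\[
\log(1/\delta)\,\E\Psi(\bar M+W)\;\ge\;\E\,\Xi(\bar M+W)-\log\Big(\delta+\tau^2+\frac{\|\bar M\|_F^2}{L^2}\Big).
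\]
If $M$ is a standard Gaussian matrix, then $\E\Psi(M)\le1$.
\end{lemma}

For small $\tau$, almost all of the mean of $\Psi$ comes from the rare event $\sigma_{\min}(M)\lesssim\eta$. Lemma~\ref{lem:psh} shows that $cL^2$ measurements cannot rule out this event. An approximate solution of~\eqref{eq:primal} does rule it out, since the event makes the solution large.

\begin{remark}
Theorem~\ref{th:main} counts measurements, not arithmetic operations, and its two bounds differ by logarithmic factors. We prove a lower bound that grows with $\log(1/\varepsilon)$ only in the kernel model of Section~\ref{sec:kernel}. For non-quadratic $f$ and a decaying spectrum, we do not know whether the lower bound is attained.
\end{remark}

\subsection{Consequences for standard spectral decays}

Table~\ref{tab} evaluates Theorem~\ref{th:main} on the three decays considered in~\cite{LPP}, with $\sigma_n^2\le\lambda\le1/2$. For adaptive subspaces and conjugate gradients, the spectral term multiplies the dimension. For the optimal method it is added to the dimension. In particular, when $\sigma_j=j^{-\beta}$ with $\beta\le1$, the whole problem costs no more measurements than a polylogarithmic number of matrix-vector products.

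\begin{table}[h!]
\centering
\caption{Number of measurements at constant accuracy, up to logarithmic factors for the first two rows. The exponent $\beta>1/2$ is fixed. See Appendix~\ref{app:table}.}\label{tab}
\begin{tabular}{lccc}
\toprule
& $\sigma_j=\one\{j\le\rho\}$ & $\sigma_j=e^{-j}$ & $\sigma_j=j^{-\beta}$\\
\midrule
Adaptive subspaces~\cite{LPP} & $d\rho$ & $d\log(1/\lambda)$ & $d\lambda^{-1/(2\beta)}$\\
Conjugate gradients~\cite{AL} & $d\min\{\rho,\lambda^{-1/2}\}$ & $d\log(1/\lambda)$ & $d\lambda^{-1/(2+2\beta)}$\\
Optimal order $d+\cD$ & $d+\rho\min\{\rho,\lambda^{-1/2}\}$ & $d+\log^2(1/\lambda)$ & $d+\lambda^{-1/(1+\beta)}$\\
\bottomrule
\end{tabular}
\end{table}

\section{An algorithm for near-optimal adaptive sketching}\label{sec:alg}

\subsection{A sketched iteration of fractional order}

The optimality conditions of~\eqref{eq:primal} can be written as a linear system whose matrix is the identity plus a skew-symmetric matrix. We solve such systems while observing only a small sketch of each residual. If $G$ has $m$ rows and i.i.d.\ $\mathcal N(0,1/m)$ entries, then $G^\top Gr$ has mean $r$ and covariance $(\|r\|^2I+rr^\top)/m$. The next result, proved in Appendix~\ref{app:frac}, covers noise of this kind.

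\begin{lemma}[Fractional iteration]\label{lem:frac}
Let $U=I+Z$ with $Z$ real and skew-symmetric. Let $0<\theta\le1/4$ and $\alpha=1-\theta$, and define $a_t$ by $(1-w)^{-\alpha}=\sum_{t\ge0}a_tw^t$. Starting from $z_0=0$, set
\begin{equation}\label{eq:frac}
r_t=g-Uz_t,\qquad z_{t+1}=h\sum_{i=0}^ta_{t-i}(r_i+\zeta_i).
\end{equation}
Assume that, given the past, $\zeta_i$ is centered with covariance at most $\frac2m\|r_i\|^2I$. If the step size satisfies $0<h\le c\,\theta\min\{1/\|U\|,\,m/\|U\|_*\}$, then $\sum_{t\ge0}\E\|r_t\|^2\le Ch^{-1/\alpha}\|g\|^2$.
\end{lemma}

\subsection{Elimination of the large singular values}

The large singular values make $\|U\|_*$ large. We remove them by one step of block elimination on the adaptive subspace $\range(BS)$. This subspace is never formed, since only a small two-sided sketch is needed.

\begin{algorithm}[H]
\DontPrintSemicolon
\SetKwInOut{Input}{Input}
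\Input{Measurement access to $B\in\R^{N\times N}$, a vector $g$ and a sketch size $m$.}
Draw Gaussian matrices $S\in\R^{N\times m}$ and $\Omega\in\R^{2m\times N}$, and measure $\Omega BS$.\;
Define, without forming them, $\Pi=BS(\Omega BS)^\dagger\Omega$ and $E=(I-\Pi)B$.\;
Solve $Ev=(I-\Pi)g$ approximately over $v\perp\range(S)$, by restarting~\eqref{eq:frac} on the skew-symmetric embedding of $E$, with sketches of size $m$.\;
Return $\wt z=v+S(\Omega BS)^\dagger\Omega(g-Bv)$.\;
\caption{Two-sided adaptive sketching. The parameters are set in Appendix~\ref{app:solver}.}\label{alg}
\end{algorithm}

\begin{proposition}[General linear systems]\label{prop:solver}
Suppose that $1\le\sigma_j(B)\le\bar s_j$ for a known non-increasing sequence $\bar s_j$, and let $\Lambda=\sum_{j=1}^N\min\{j,\bar s_j\}$. For $\varepsilon\in(0,1)$, a vector $\wt z$ with $\|B\wt z-g\|\le\varepsilon\|g\|$ can be found with probability at least $2/3$ from $C\Lambda\log(2N)\log(2/\varepsilon)$ measurements of the form $u^\top Bv$.
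\end{proposition}

\section{Application to kernel methods and positive definite systems}\label{sec:kernel}

In kernel ridge regression, the algorithm measures a positive semi-definite matrix $K\in\R^{n\times n}$ whose $j$-th eigenvalue is at most $\sigma_j^2$. The solution is $w^*=(K+\lambda I)^{-1}b$. Let $\|w\|_\circ$ be any one of $\|K^{1/2}w\|$, $\|w\|$ and $\|(K+\lambda I)w\|$. The first is the criterion of~\cite{LPP}, and the last is that of~\cite{DEM}. Let $T_K(\varepsilon)$ be the least number of measurements of $K$ that guarantees $\|\wt w-w^*\|_\circ\le\varepsilon\|w^*\|_\circ$ with probability at least $2/3$. The next result is proved in Appendix~\ref{app:kernel}.

\begin{theorem}[Complexity of kernel sketching]\label{th:kernel}
For every $\varepsilon\le1/2$, we have
\[
T_K(\varepsilon)\le C(n+\cW)\log(2n)\log(2\kappa/\varepsilon).
\]
Further, for every index $j$ with $\min\{j,s_j\}\ge C$,
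\[
T_K(\varepsilon)\ge c\,j\min\Big\{j,\ \min\Big\{s_j,\frac j{\log j}\Big\}\log\frac1\varepsilon\Big\}.
\]
In particular, $n+T_K(\varepsilon)$ equals $n+\cW$ up to logarithmic factors.
\end{theorem}

For a flat profile, the lower bound with $j=n$ is matched by the Chebyshev iteration, which has the worst-case rate of conjugate gradients, or by reading the whole matrix.

\begin{corollary}[Optimality of conjugate gradients]\label{cor:cg}
Let $n,\kappa\ge C$ and $\varepsilon\le1/2$, and suppose that $\sqrt\kappa\le n/\log n$ or that $\varepsilon\le1/n$. Solving $Hw=b$ to relative error or relative residual $\varepsilon$, for all symmetric $H$ with $I\preceq H\preceq\kappa I$, takes
$\Theta\big(n\min\{n,\sqrt\kappa\log(1/\varepsilon)\}\big)$ measurements of $H$.
\end{corollary}

Dividing by $n$ recovers the positive definite bounds of~\cite{DEM,Sha} up to constants, now with the dimension linear in the number of products. In the range excluded by Corollary~\ref{cor:cg}, we lose at most a factor $\log n$. For function values at constant accuracy, the bound of~\cite{Dorn} avoids this loss.

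As in~\cite{Dorn}, we work with Wishart densities on affine slices. The new step is to push $k$ eigenvalues to zero, one at a time, while losing only a factor $e^{-O(k^2)}$ in probability. Let $C_1=20000$, let $N$ and $k$ be integers with $\log N\le k\le N/(10C_1)$, and set
\[
r=C_1k,\qquad t=r^2/N.
\]
Fix $\gamma\in(0,1/N]$. For $0\le i\le k$, let $\PP_i$ be the law of $X=O\,\mathrm{diag}(z_1,\dots,z_i,Y)\,O^\top$, where all the variables are independent, $O$ is Haar orthogonal, each $z_a$ is uniform on $[0,\gamma]$, and $Y\succeq0$ has size $N-i$ and density proportional to $\det(Y+tI)^ie^{-\tr Y}$.

\begin{proposition}[Planting a kernel]\label{prop:plant}
Let $\cE$ be an event decided by a randomized algorithm from at most $N^2/16$ measurements of $X$. If $\PP_0(\cE)\ge e^{-3k^2}$, then $\PP_k(\cE)\ge e^{-6kr}$.
\end{proposition}

The bound does not depend on $\gamma$. A very accurate solver contradicts it, because a small residual forces the right-hand side to be almost orthogonal to the planted kernel.

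\appendix

\section{Proof of main results}

By rescaling, we assume that $\lambda=1$. In the lower bounds, the unknown matrix has a density on a Euclidean space and is independent of the seed and of the right-hand side. We denote by $\cF$ the $\sigma$-field generated by the seed, the right-hand side and the answers. By Gram--Schmidt, we may assume that the queries are orthonormal. Applying Fubini's theorem one query at a time shows that, given $\cF$, the matrix has its prior density, restricted to the affine slice consistent with the answers and renormalized.

\subsection{Proof of Theorem~\ref{th:main} and Corollary~\ref{cor:flat}}\label{app:main}

\paragraph{One Gaussian block.}
Let $M\in\mathbb C^{L\times L}$ and $b\in\mathbb C^L$ be independent standard Gaussians, and set $\xi=L^{-1/2}M^\hh Pb$. We use three classical facts. The variable $y=L\sigma_{\min}^2(M)$ is exponential with mean one~\cite{Ede}. So is $\|M^{-1}e_1\|^{-2}$, the squared distance from the first row to the span of the others. Finally, $\det(MM^\hh)$ is distributed as a product of independent Gamma variables with shapes $1,\dots,L$.

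Let $\Xi_0\le\Xi$ be the value of $\Xi$ at $\eta=0$. With $\psi$ the digamma function, $\E\,\Xi_0=\psi(L+1)-1-\log L\ge-1$. By the arithmetic-geometric mean inequality, $(\Xi_0)_+\le\|M\|_F^2/(eL^2)$. Further, $\|\xi\|^2\le\|M^{-1}b\|^2/L$, and Lemma~\ref{lem:psh} gives $\E\tr P\le\sqrt L/\eta$. It follows that
\begin{equation}\label{eq:facts}
\E\,\Xi_-\le1+\frac1e,\qquad \PP(\|\xi\|>2)\le\frac14,\qquad \E\big[\eta^2b^\hh Pb\big]\le\tau.
\end{equation}
Define $\Psi_0=\tau^2(\tau^2+y)^{-2}\,\one\{\|\xi\|>4\}$, so that $0\le\Psi_0\le\min\{\Psi,\tau^{-2}\}$. We have $\|\xi\|\ge|g|\sqrt y/(y+\tau^2)$, where $g$ is the component of $b$ along the last left singular vector of $M$. This component is a standard Gaussian independent of $M$. Substituting $y=\tau^2v$, we get
\[
\E\Psi_0\ge\int_0^\infty\frac{\exp\big(-\tau^2v-16\tau^2(1+v)^2/v\big)}{(1+v)^2}\,dv.
\]
The integral does not depend on $L$ and tends to $1$ as $\tau\to0$. We fix $\tau\le e^{-6}$ such that it is at least $7/8$. Since $\E\Psi\le1$,
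\begin{equation}\label{eq:psi0}
\E(\Psi-\Psi_0)\le1/8.
\end{equation}

\paragraph{The hard instance.}
For $\Gamma\ge4$, Gaussian concentration gives $q:=\PP(\|M\|>\Gamma\sqrt L)\le e^{-(\Gamma-3)^2L}$. We fix a universal $\Gamma$ such that, for all $L\ge1$,
\begin{equation}\label{eq:q}
q\le e^{-12}/8,\qquad 25L^2\tau^{-3}\sqrt{2q}\le0.3.
\end{equation}
Fix an index $j$, set $L=\lfloor(\tau/\Gamma)\min\{j,s_j\}\rfloor$, and suppose that $L\ge1$. Let $J=\lfloor j/(2L)\rfloor$. Draw independent standard Gaussian matrices $M_1,\dots,M_J$, each conditioned on $\|M_i\|\le\Gamma\sqrt L$, and independent standard Gaussian vectors $b_1,\dots,b_J$. The law of $(M_i,b_i)$ is at most $4/3$ times the unconditioned law. Hence \eqref{eq:facts} and \eqref{eq:psi0} hold for it with an extra factor $4/3$.

Identify $\mathbb C$ with $\R^2$, and let $A=\bigoplus_iM_i/\eta$ and $b=(b_i)_i$, padded with zeros. The matrix $A$ has rank at most $j$ and norm at most $\Gamma L/\tau\le s_j$, so it respects the profile. The $i$-th block of $x^*$ is $\tau\xi_i$. Moreover $2F(x^*)=\sum_i\eta^2b_i^\hh P_ib_i$, which has mean at most $2J\tau$. We prove the following claim.

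\medskip\noindent
\emph{Claim. No algorithm with $T\le e^{-12}JL^2/4$ measurements achieves}
\begin{equation}\label{eq:claim}
\|\wt x-x^*\|^2\le\frac{\tau^3}{100}\cdot2F(x^*)\quad\text{\emph{with probability at least} }1-\frac{\tau^2}{50}.
\end{equation}

\paragraph{The posterior is almost Gaussian.}
A measurement of $A$ is the real part of a complex linear functional of $\mathbf M=(M_i)_i$, and we reveal the full complex value. We may thus assume that the queries $G_1,\dots,G_T$ are orthonormal over $\mathbb C$. Let $\bar{\mathbf M}$ be the projection of $\mathbf M$ onto their span, which is $\cF$-measurable. Without the conditioning on the norms, the answers would form a standard Gaussian vector in $\mathbb C^T$. The posterior would then be the law $\mathcal G_\cF$ of $\bar{\mathbf M}$ plus a standard Gaussian on the orthogonal complement of the queries.

The relative entropy of our prior with respect to the unconditioned one is $-J\log(1-q)\le2Jq$. By the chain rule, this bounds both the relative entropy of the answers and the mean relative entropy of the posterior with respect to $\mathcal G_\cF$. Talagrand's inequality~\cite{Tal} states that the squared $2$-Wasserstein distance to a standard complex Gaussian is at most the relative entropy. Therefore $\E\|\bar{\mathbf M}\|_F^2\le2T+4Jq$. It also yields a random $\mathbf M'$ with law $\mathcal G_\cF$ given $\cF$ and such that $\E\|\mathbf M-\mathbf M'\|_F^2\le2Jq$.

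Choose a block index uniformly and independently, add it to $\cF$, and drop it from the notation. With $\delta=e^{-12}$, we obtain
\begin{equation}\label{eq:block}
\E\|\bar M\|_F^2\le\delta L^2,\qquad \E\|M-M'\|_F^2\le2q.
\end{equation}

\paragraph{Proof of the claim.}
Suppose that~\eqref{eq:claim} holds. Let $\tau\wt\xi$ be the chosen block of $\wt x$, and let $p=\PP(\|\wt\xi-\xi\|>1)$. By Markov's inequality,
\[
p\le\frac{\tau^2}{50}+\frac{\tau^3}{100}\cdot\frac{2J\tau}{J\tau^2}=\frac{\tau^2}{25}.
\]
The event $\cE=\{\|\wt\xi\|\le3\}$ belongs to $\cF$, and $\PP(\cE)\ge1-\frac13-p\ge\frac12$. Given $\cF$, the matrix $M'$ satisfies the assumptions of Lemma~\ref{lem:psh}. Using $\tau^2\le\delta$, Jensen's inequality and~\eqref{eq:block}, we find
\[
\E\big[\one_\cE\,(12\Psi-\Xi)(M')\big]\ge-\E\Big[\one_\cE\log\Big(2\delta+\frac{\|\bar M\|_F^2}{L^2}\Big)\Big]\ge-\frac12\log(4\delta)=6-\log2.
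\]
The partial derivatives of $\Psi$ and $\Xi$ with respect to a singular value are bounded by $2\eta^{-3}$ and $(L\eta)^{-1}$. By Mirsky's inequality, $12\Psi-\Xi$ is thus $25L^2\tau^{-3}$-Lipschitz in the Frobenius norm. By~\eqref{eq:q} and~\eqref{eq:block}, replacing $M'$ by $M$ costs at most $0.3$. Since $\E\,\Xi_-(M)\le2$, we conclude that
\[
\E[\one_\cE\Psi(M)]\ge\frac{6-\log2-0.3-2}{12}\ge\frac14.
\]
On the other hand, $\one_\cE\Psi_0$ vanishes unless $\|\wt\xi-\xi\|>1$. Hence
\[
\E[\one_\cE\Psi(M)]\le\E(\Psi-\Psi_0)+\tau^{-2}p\le\frac16+\frac1{25}<\frac14.
\]
This contradiction proves the claim.

\paragraph{The lower bound.}
Take an algorithm with relative error $\varepsilon_0$ and success probability $2/3$. Run it a constant number of times, and return the output that is the center of the smallest ball containing a strict majority of the outputs. This gives relative error $3\varepsilon_0$ with probability at least $1-\tau^2/50$. Since $\|x^*\|^2\le2F(x^*)$, it achieves~\eqref{eq:claim} when $\varepsilon_0$ is small. Let $j$ attain the maximum in $\cD$. If $L\ge1$, the claim gives $T_A(\varepsilon_0)\ge cJL^2\ge c\cD$. If $L=0$, then $\cD\le Cd$.

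It remains to show that $T_A(\varepsilon_0)>d/2$. Let $A=a\,e_1g^\top$ and $b=e_1$, with $g\sim\mathcal N(0,I_d)$, so that $x^*=ag/(1+a^2\|g\|^2)$. With probability at least $8/9$, we have $\|g\|\le3\sqrt d$. On this event and for small enough $a>0$, the matrix respects the profile and success implies $\|\wt x/a-g\|\le6\varepsilon_0\sqrt d$. This inequality must therefore hold with probability at least $5/9$. After at most $d/2$ measurements, $g$ still has a standard Gaussian component in $\ell\ge d/2$ dimensions. The probability is then at most $\PP(\chi^2_\ell\le72\varepsilon_0^2\ell)$, which is below $1/2$ for small $\varepsilon_0$.

\paragraph{The upper bound.}
We apply Proposition~\ref{prop:solver} to
\begin{equation}\label{eq:B}
B=\begin{pmatrix}I&A^\top\\-A&I\end{pmatrix},\qquad g=\begin{pmatrix}A^\top b\\0\end{pmatrix},
\end{equation}
for which $B^{-1}g=(x^*,Ax^*)$. We may take $\bar s_j=1+s_{\lceil j/2\rceil}$, with $s_j=0$ for $j>n$, so that $\Lambda\le2d+4\cW$. A bilinear measurement of $B$ costs two bilinear measurements of $A$, and $g$ costs $d$. Since $\|B^{-1}\|\le1$ and $\|A^\top b\|\le\kappa\|x^*\|$, a relative residual $\varepsilon/\kappa$ suffices.

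\paragraph{Proof of Corollary~\ref{cor:flat}.}
Both upper bounds follow from the Chebyshev iteration on the normal equations, or from reading the matrix. The first lower bound is a case of Theorem~\ref{th:main}. For the second, take $n=\lfloor N/2\rfloor$, $d=N-n$, $j=n$ and the flat profile $\chi/2$. The matrix $B$ in~\eqref{eq:B} then has singular values in $[1,\chi]$. With right-hand side $(0,-b)$, the solution is $(x^*,Ax^*-b)$, whose squared norm is $2F(x^*)$. After the same repetition as above, a solver achieves~\eqref{eq:claim}. Hence it needs $cJL^2\ge cN\min\{N,\chi\}$ measurements. \qed

\subsection{Proof of Theorem~\ref{th:kernel}}\label{app:kernel}

\paragraph{The lower bound.}
Set $N=j$. By taking $K=(H-I)\oplus0$, an algorithm with $T$ measurements solves every $N\times N$ system with $2I\preceq H\preceq s_j^2I$. Let
\[
k=\big\lceil\max\{\log N,\,6C_1,\,5N/s_j\}\big\rceil,\qquad r=C_1k,\qquad \gamma=e^{-8r}/(2N).
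\]
Since $\min\{j,s_j\}\ge C$, we have $k\le N/(10C_1)$. Given measurement access to $X$, set $H=(2N/k^2)X$ and run $q=\lceil9r/\log(1/\varepsilon)\rceil$ rounds of iterative refinement on $Hw=e_1$. Each round calls the algorithm on the current residual, adds the result to the current solution, and measures the new residual. This costs $q(T+N)$ measurements. With $\wt w$ the final solution, define
\[
\cE=\big\{\|H\wt w-e_1\|\le e^{-8r}\ \text{ and }\ \|\wt w\|\le1\big\}.
\]

Under $\PP_0$, the density of $X$ is proportional to $e^{-\tr X}$ on the positive cone. The event $X\succeq(k^2/N)I$ thus has probability $e^{-k^2}$, and given this event, $X-(k^2/N)I$ again has law $\PP_0$. This is the law of $\frac12GG^\top$ with $G\in\R^{N\times(N+1)}$ standard Gaussian. Therefore, with probability at least $e^{-k^2}/2$, the spectrum of $X$ lies in $[k^2/N,10N]$. In that case $2I\preceq H\preceq s_j^2I$, and $H$ has condition number at most $e^r$.

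For such an $H$, all the calls succeed with probability at least $(2/3)^q\ge e^{-6r}\ge e^{-k^2}$. The relative error in $\|\cdot\|_\circ$ is then at most $e^{-9r}$. For each of the three norms, the relative residual is at most the condition number times the relative error. It is thus at most $e^{-8r}$, which also gives $\|\wt w\|\le1$. We conclude that $\PP_0(\cE)\ge e^{-3k^2}$.

Under $\PP_k$, let $V$ consist of the first $k$ columns of $O$. Since $\|V^\top H\|\le2N\gamma=e^{-8r}$, the event $\cE$ implies $\|V^\top e_1\|\le2e^{-8r}$. The vector $V^\top e_1$ consists of $k$ coordinates of a uniform unit vector, so its density is at most $(N/2\pi)^{k/2}$. Hence
\[
\PP_k(\cE)\le\big(2\sqrt Ne^{-8r}\big)^k<e^{-6kr}.
\]
By Proposition~\ref{prop:plant}, we must have $q(T+N)>N^2/16$. This gives the stated lower bound for $T+N$. That bound exceeds $2N$ once $\min\{j,s_j\}$ is large enough, so it holds for $T$ with half the constant.

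\paragraph{The upper bound.}
Let $H=I+K$. We use the notation and parameters of Appendix~\ref{app:solver} with $B=H^{1/2}$ and $\bar s_j=1+s_j$, so that $\Lambda\le n+\cW$. If $n\le2m$, we read the matrix. Otherwise we measure $S^\top HS$ and define
\[
H'=H-HS(S^\top HS)^{-1}S^\top H=H^{1/2}P^\perp H^{1/2},
\]
viewed as an operator on $\range(S)^\perp$. Write $\|v\|_H^2=v^\top Hv$. Since $\|v\|_{H'}=\min_a\|v-Sa\|_H$, we have $H'\succeq I$ on this subspace. By~\eqref{eq:range} and $H'\preceq H$, with probability at least $0.9$ we have $\|H'\|^{1/2}\le C\Lambda/m$ and $\tr H'^{1/2}\le C\Lambda$. For a right-hand side $g$, set
\[
g'=g-HS(S^\top HS)^{-1}S^\top g,\qquad v^*=H'^{-1}g',\qquad w(v)=v+S(S^\top HS)^{-1}S^\top(g-Hv).
\]
Then $\|w(v)-H^{-1}g\|_H=\|v-v^*\|_{H'}$ and $\|g'\|\le\sqrt\kappa\,\|H^{-1}g\|_H$.

Let $R=(H'-I)^{1/2}$ and $U=\left(\begin{smallmatrix}I&R\\-R&I\end{smallmatrix}\right)$. The singular values of $U$ are those of $H'^{1/2}$, each repeated twice. The solution of $Uz=(g',0)$ is $(v^*,Rv^*)$. We never measure $R$. Instead, we store a vector $(v,Ru)$ as the pair $(v,u)$, and use the identity
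\[
U(v,Ru)=\big(v+(H'-I)u,\ R(u-v)\big).
\]
In~\eqref{eq:frac}, the second block of each residual is then available exactly in this form. We sketch only the first block, which takes $O(m)$ measurements of $H$. Lemma~\ref{lem:frac} applies, and as in~\eqref{eq:epoch}, each restart divides the expected residual by ten at a cost of $C\Lambda\log(2n)$ measurements. The residual at $(v,Ru)$ is at least $\|v-v^*\|_{H'}$.

Finally, take $g=Kb$ and $\wt w=b-w(v)$, noting that $w^*=b-H^{-1}g$. For each of the three norms, we have $\|\cdot\|_\circ\le\sqrt\kappa\|\cdot\|_H$ and $\|H^{-1}g\|_H=\|Kw^*\|_H\le\kappa^{3/2}\|w^*\|_\circ$. By Markov's inequality, $C\log(2\kappa/\varepsilon)$ restarts suffice. \qed

\section{Proofs of intermediate results}

\subsection{Lemma~\ref{lem:psh} -- Near-singularity on Gaussian slices}

Let $Q=(M^\hh M+\eta^2I)^{-1}$. For any direction $G$,
\[
\partial_z\partial_{\bar z}\,\Xi(M+zG)\big|_{z=0}=\frac1L\tr\big(G^\hh PG(I-M^\hh PM)\big)=\frac{\eta^2}L\tr(G^\hh PGQ)\ge0.
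\]
The complex Hessian of $\Xi$ is thus positive semi-definite, with trace $\eta^2\tr P\tr Q/L=\Psi$.

Set $\varphi(v)=\E\,\Xi(\bar M+\sqrt v\,W)$. The circular means of a subharmonic function are convex in the logarithm of the radius. Since $W$ is circularly symmetric, $\varphi$ is convex in $\log v$, and so
\[
\varphi(1)-\varphi(\delta)\le\varphi'(1)\log(1/\delta).
\]
By Gaussian integration by parts, $\varphi'(1)$ is the expected inner product of the complex Hessian with the covariance of $W$. Hence $\varphi'(1)\le\E\Psi(\bar M+W)$, with equality if $W$ is standard. By the arithmetic-geometric mean inequality and Jensen's inequality, $\varphi(\delta)\le\log(\eta^2/L+\|\bar M\|_F^2/L^2+\delta)$. This proves the first statement. If $\bar M=0$ and $W=M$ is standard, then $\E\Psi=\varphi'(1)=L^{-1}\E\tr(MM^\hh P)\le1$. \qed

\subsection{Lemma~\ref{lem:frac} -- Fractional iteration}\label{app:frac}

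Write $r(w)=\sum_tr_tw^t$, and similarly for $z$ and $\zeta$. The recursion~\eqref{eq:frac} reads $z(w)=hw(1-w)^{-\alpha}(r(w)+\zeta(w))$ and $r(w)=g/(1-w)-Uz(w)$. Therefore $r(w)=\Phi(w)g-\Upsilon(w)\zeta(w)$, where
\[
\Phi(w)=(1-w)^{-\theta}\big((1-w)^\alpha I+hwU\big)^{-1},\qquad
\Upsilon(w)=hwU\big((1-w)^\alpha I+hwU\big)^{-1}.
\]
The matrix $U$ is normal, and its eigenvalues have real part one. Fix an eigenvalue $\nu$, and let $\rho=h|\nu|$. We may assume that $\rho\le\theta/8$. For $|w|\le1$, write
\[
D:=(1-w)^\alpha+h\nu w=X+h\nu,\qquad X=(1-w)^\alpha\big(1-h\nu(1-w)^\theta\big).
\]
We have $|\arg X|\le\alpha\pi/2+\arcsin(\theta/4)\le\pi/2-\theta$ and $|\arg\nu|\le\pi/2-1/|\nu|$. With $\phi=\theta+1/|\nu|$, it follows that $|D|\ge(|X|+\rho)\sin(\phi/2)$. We also have $|D|\ge\big||X|-\rho\big|$, and $|X|$ lies within a factor $1\pm\theta/4$ of $|1-w|^\alpha$. Combining these bounds,
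\[
|D|\ge c\,\Big(\big||1-w|^\alpha-\rho\big|+\phi\rho\Big).
\]
In particular, $1/D$ is bounded and analytic in the unit disc, and Parseval's identity applies to $\Phi$ and $\Upsilon$.

For $\beta\in\{0,\theta\}$, let $I_\beta$ be the mean of $|1-w|^{-2\beta}|D|^{-2}$ over the unit circle. The left half of the circle contributes $O(1)$. On the right half, arc length is comparable to $d|1-w|$, and we substitute $|1-w|=(\rho v)^{1/\alpha}$. This gives
\[
I_\beta\le C+C\rho^{(1-2\beta)/\alpha-2}\int_0^\infty\frac{v^{(1-2\beta)/\alpha-1}}{(|v-1|+\phi)^2}\,dv\le\frac C\phi\,\rho^{(1-2\beta)/\alpha-2},
\]
because the exponent of $v$ lies in $[-1/3,1/3]$. Thus $\rho^2I_0\le C\rho/\theta$ and $I_\theta\le C|\nu|\rho^{-1/\alpha}\le Ch^{-1/\alpha}$. The Taylor coefficients of $\Phi$ and $\Upsilon$ therefore satisfy
\[
\sum_t\|\Phi_tg\|^2\le Ch^{-1/\alpha}\|g\|^2,\qquad \sum_t\|\Upsilon_t\|_F^2\le\frac{Ch\|U\|_*}\theta\le\frac m4,
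\]
where the last step uses the assumption on $h$. Since $\Upsilon_0=0$ and the $\zeta_i$ are martingale differences,
\[
\E\|r_t\|^2\le\|\Phi_tg\|^2+\frac2m\sum_{i<t}\|\Upsilon_{t-i}\|_F^2\,\E\|r_i\|^2.
\]
We sum over $t\le T$, absorb the last term into the left-hand side, and let $T\to\infty$. \qed

\subsection{Proposition~\ref{prop:solver} -- Analysis of Algorithm~\ref{alg}}\label{app:solver}

Let $k\ge1$ be the number of indices with $\bar s_j\ge j$, and set $m=4k$. Then $N\le\Lambda\le N^2$, $m^2\le32\Lambda$ and $\sum_{j>k}\bar s_j\le\Lambda$. If $N\le2m$, we read the whole matrix. We now assume that $N>2m$.

\paragraph{The eliminated matrix.}
Let $Q$ be an orthonormal basis of $\range(BS)$, and let $P^\perp=I-QQ^\top$. Theorems~10.5 and~10.6 of~\cite{HMT}, with target rank and oversampling both equal to $2k$, give
\begin{equation}\label{eq:range}
\E\|P^\perp B\|+\frac{\E\|P^\perp B\|_F}{\sqrt m}\le C\Big(\bar s_{2k+1}^2+\frac1k\sum_{j>2k}\bar s_j^2\Big)^{1/2}\le\frac{C\Lambda}m,
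\end{equation}
where the last step uses $\bar s_{2k+1}\le\Lambda/k$. Next, $I-\Pi=P^\perp-Q(\Omega Q)^\dagger\Omega P^\perp$, and $\Omega Q$ is independent of $\Omega P^\perp$ given $S$. By Propositions~10.1 and~10.2 of~\cite{HMT}, a standard Gaussian matrix $G$ satisfies $\E\|XGY\|\le\|X\|\|Y\|_F+\|X\|_F\|Y\|$, and we have $\E\|(\Omega Q)^\dagger\|_F\le C$ and $\E\|(\Omega Q)^\dagger\|\le C/\sqrt m$. Hence, for any fixed matrix $Y$,
\[
\E_\Omega\|(I-\Pi)Y\|\le C\big(\|P^\perp Y\|+m^{-1/2}\|P^\perp Y\|_F\big).
\]
With probability at least $0.9$, we therefore have $\|E\|\le C\Lambda/m$ and $\|(I-\Pi)g\|\le C\|g\|$. We condition on this event. Since $E-B$ has rank $m$, we have $\sigma_{j+m}(E)\le\bar s_j$. It follows that $\|E\|_*\le(m+k)\|E\|+\Lambda\le C\Lambda$.

The range of $E$ is the kernel of $(\Omega BS)^\dagger\Omega$, which is a known subspace of dimension $N-m$. For $v\perp\range(S)$, we have $Ev=B(v-Sa)$ for some $a$, and so $\|Ev\|\ge\|v\|$. In known orthonormal bases, $E$ thus restricts to a square matrix $B'$ with $\sigma_{\min}(B')\ge1$. The output of Algorithm~\ref{alg} satisfies $B\wt z-g=Ev-(I-\Pi)g$. It is therefore enough to solve a system $B'v=g'$ to relative residual $c\varepsilon$.

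Any $\ell$ linear functionals of $Ev$ cost $\ell+2m$ bilinear measurements, since we first measure $\Omega Bv$ to obtain $a$. In the same way, $\ell$ functionals of $E^\top u$ cost $\ell+m$ measurements.

\paragraph{The iteration.}
Let $Z=\left(\begin{smallmatrix}0&-B'^\top\\B'&0\end{smallmatrix}\right)$ and $U=I+Z$. Then $\|U\|\le C\Lambda/m$, $\|U\|_*\le C\Lambda$ and $\|U^{-1}\|\le2^{-1/2}$. Choose
\[
\theta=1/\log(e^4\Lambda),\qquad h=c\,\theta m/\Lambda,
\]
so that $h^{-1/\alpha}\le C/h$. For a known right-hand side $g_0$, run~\eqref{eq:frac} with $r_i+\zeta_i=G_i^\top G_ir_i$, where the $G_i$ are independent Gaussian sketches with $m$ rows. Stop at a uniformly random time $t<\lceil C/h\rceil$. By Lemma~\ref{lem:frac},
\begin{equation}\label{eq:epoch}
\E\|r_t\|\le\|g_0\|/10.
\end{equation}
Including one exact residual at the end, this costs $O(m/h+N)\le C\Lambda\log(2N)$ measurements.

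We solve $Zz=(0,g')$ by taking $g_0$ to be the current residual and adding $z_t$ to the current solution. The new residual is $g_0-Zz_t=r_t+U^{-1}(g_0-r_t)$. Its expected norm is at most $(0.1+1.1/\sqrt2)\|g_0\|\le0.9\|g_0\|$. After $C\log(2/\varepsilon)$ restarts, the relative residual is at most $c\varepsilon$ with probability at least $0.9$. The first block of $z$ is then the required vector $v$. \qed

\subsection{Proposition~\ref{prop:plant} -- Planting a kernel}

Let $\ell=N-i$ and $\Theta=t\tr(Y+tI)^{-1}$. Under $\PP_i$, the ordered eigenvalues $0\le y_1\le\dots\le y_\ell$ of $Y$ have density
\begin{equation}\label{eq:eig}
\frac1{\mathcal Z_i}\prod_{a<b}(y_b-y_a)\prod_a(y_a+t)^ie^{-y_a}.
\end{equation}

\paragraph{Three estimates.}
We first show that, for $0\le i\le k$,
\begin{equation}\label{eq:three}
\E_i\log\det(I+tY^{-1})\le3r,\qquad \E_i\,2^{i\Theta}\le e^{2ir},\qquad \PP_i\big(\tr(Y-9NI)_+>rN\big)\le e^{-r^2}.
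\end{equation}
Replace $t$ in~\eqref{eq:eig} by any $u>0$, and fix $v>0$. Integration by parts along the vector field $(y_a/(y_a+v))_a$ has no boundary terms, and gives
\[
\E\Big[\sum_a\frac v{(y_a+v)^2}+\sum_{a<b}\frac v{(y_a+v)(y_b+v)}+\sum_a\frac{y_a}{y_a+v}\Big(\frac i{y_a+u}-1\Big)\Big]=0.
\]
Hence $\frac v2\E\big(\tr(Y+vI)^{-1}\big)^2\le N$, and so $\E\tr(Y+vI)^{-1}\le\sqrt{2N/v}$. Taking $u=t$ and integrating over $v\in(0,t)$ gives the first estimate.

Taking $v=u$ shows that the logarithm of the normalizing constant has derivative at most $i\sqrt{2N/u}$ in $u$. Integrating over $u\in(t,2t)$, we get $\E_i\big(\det(Y+2tI)/\det(Y+tI)\big)^i\le e^{2ir}$. The ratio of determinants is at least $2^\Theta$, because $1+x\ge2^x$ on $[0,1]$. This gives the second estimate.

For the third, $Y+tI$ has the law of $\frac12GG^\top$ conditioned on being at least $tI$, where $G$ is a standard Gaussian matrix of size $\ell\times(\ell+1+2i)$. Shifting the Wishart density shows that the conditioning event has probability at least $e^{-t\ell}\ge e^{-r^2}$. Moreover,
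\[
\tr\big(\tfrac12GG^\top-9NI\big)_+\le\sum_a\big(\sigma_a(G)-3\sqrt N\big)_+^2.
\]
The right-hand side is the squared Frobenius distance from $G$ to the set $\{\|\cdot\|\le3\sqrt N\}$, which has Gaussian measure at least $1/2$. By Gaussian concentration, the probability in~\eqref{eq:three} is at most $e^{r^2-rN/2}\le e^{-r^2}$, as $r\le N/10$.

Let $p_i=\PP_i(\cE)$. We prove by induction that $p_i\ge e^{-3k^2-5ir}$, which implies the proposition. Fix $i<k$ and assume this bound, so that $p_i\ge e^{-6kr}$.

\paragraph{Slices have mass near the boundary of the cone.}
Add $O$, $z_1,\dots,z_i$ and $\tr Y$ to $\cF$. Given $\cF$, the matrix $Y$ has density proportional to $\det(Y+tI)^i$ on an affine slice of the positive cone. The dimension of this slice is at least $\ell(\ell+1)/2-N^2/16-1\ge N^2/16$.

Call the slice tame if $\tr(Y-9NI)_+\le rN$ has positive conditional probability. In a tame slice, fix a point $Y_0$ with this property, and note that $\|Y_0\|\le N^2$. Consider the dilation
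\[
Y\longmapsto Y'=Y+\gamma N^{-2}(Y-Y_0).
\]
Its Jacobian within the slice is at least $1+\gamma/16$. Since $Y'\succeq Y-\gamma N^{-2}Y_0\succeq Y-\gamma I$, it maps the points with $y_1\ge\gamma$ into the slice. At such points,
\[
\Big(\frac{\det(Y'+tI)}{\det(Y+tI)}\Big)^i\ge1-\frac{i\gamma}{N^2}\tr\big((Y+tI)^{-1}Y_0\big)\ge1-\frac{i\gamma(9\Theta+r)}{r^2}.
\]
The image of these points has conditional probability at most one. By a change of variables,
\[
1\ge\Big(1+\frac\gamma{16}\Big)\Big(1-\PP_i(y_1<\gamma\mid\cF)-\frac{i\gamma\,(9\E_i[\Theta\mid\cF]+r)}{r^2}\Big),
\]
and therefore
\begin{equation}\label{eq:flux}
\PP_i(y_1<\gamma\mid\cF)\ge\gamma\Big(\frac1{17}-\frac{i\,(9\E_i[\Theta\mid\cF]+r)}{r^2}\Big).
\end{equation}
Let $\cE'\in\cF$ be the event that $\cE$ occurs and the slice is tame. By~\eqref{eq:three}, we have $\PP_i(\cE')\ge p_i-e^{-r^2}\ge p_i/2\ge e^{-7kr}$. Jensen's inequality and~\eqref{eq:three} then give $i\,\E_i[\Theta\mid\cE']\le9kr/\log2\le13kr$. Integrating~\eqref{eq:flux} over $\cE'$, we obtain
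\begin{equation}\label{eq:low}
\PP_i(\cE,\ y_1<\gamma)\ge\frac{\gamma p_i}2\Big(\frac1{17}-\frac{118}{C_1}\Big)\ge\frac{\gamma p_i}{40}.
\end{equation}

\paragraph{The boundary is dominated by the next law.}
On the event $y_1<\gamma$, we regard $y_1$ as the new variable $z_{i+1}$. In~\eqref{eq:eig}, we bound $y_a-y_1\le y_a+t$ and $(y_1+t)^ie^{-y_1}\le2t^i$. Under both $\PP_i$ and $\PP_{i+1}$, the eigenvectors of $X$ are Haar distributed given the eigenvalues. The event $\cE$ depends only on $X$ and on the seed. Hence
\begin{equation}\label{eq:up}
\PP_i(\cE,\ y_1<\gamma)\le2\gamma\,\frac{t^i\mathcal Z_{i+1}}{\mathcal Z_i}\,p_{i+1}.
\end{equation}
To bound the constant, we compute the density of $y_1$ at zero under $\PP_i$. By~\eqref{eq:eig}, Jensen's inequality and~\eqref{eq:three}, it equals
\[
\frac{t^i\mathcal Z_{i+1}}{\mathcal Z_i}\,\E_{i+1}\big[\det(I+tY^{-1})^{-1}\big]\ge\frac{t^i\mathcal Z_{i+1}}{\mathcal Z_i}\,e^{-3r}.
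\]
This density is at most $N$, because shifting $Y$ by $uI$ shows that $\PP_i(y_1\ge u)\ge e^{-\ell u}$. Thus $t^i\mathcal Z_{i+1}/\mathcal Z_i\le Ne^{3r}$. Combining~\eqref{eq:low} and~\eqref{eq:up}, we get $p_{i+1}\ge p_i/(80Ne^{3r})\ge e^{-5r}p_i$, which completes the induction. \qed

\section{Proof of bounds in Table~\ref{tab}}\label{app:table}

The first row is $d$ times the sketching dimension in Table~1 of~\cite{LPP}. The second row is $d\min_k(1+k+s_{k+1})$, the standard bound for conjugate gradients with $k$ outlying eigenvalues~\cite{AL}. We now evaluate $\cD$.

In the finite-rank case, the maximum is attained at $j=\rho$. For $\sigma_j=e^{-j}$, the indices $j\le\log(1/\lambda)$ contribute at most $\log^2(1/\lambda)$, and the others contribute at most $je^{-j/2}\le1$. Conversely, $s_j\ge j$ whenever $j\le\frac14\log(1/\lambda)$.

For $\sigma_j=j^{-\beta}$, we maximize $\min\{j^2,j^{1-\beta}\lambda^{-1/2}\}$. If $\beta>1$, the maximum is of order $\lambda^{-1/(1+\beta)}$, and it is attained near $j=\lambda^{-1/(2+2\beta)}\le n$. If $\beta\le1$, the assumption $\lambda\ge n^{-2\beta}$ shows that both $\cD$ and $\lambda^{-1/(1+\beta)}$ are at most $n\le d$.

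\end{document}
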